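\documentclass[reqno,11pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\bbP}{{\mathbb{P}}}
\newcommand{\cJ}{{\mathcal{J}}}
\newcommand{\sE}{{\mathsf{E}}}
\newcommand{\e}{{\epsilon}}
\newcommand{\Spp}{\Sigma_{\mathrm{pp}}}
\newcommand{\Sac}{\Sigma_{\mathrm{ac}}}
\newcommand{\Ssc}{\Sigma_{\mathrm{sc}}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\allowdisplaybreaks \numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[A Wiener test for point spectrum]{On a Wiener test for point spectrum of Toda invariant Jacobi matrices}
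\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Jacobi matrix, point spectrum, Lyapunov exponent, Toda flow, isospectral torus, Wiener criterion, Julia set}
\subjclass{47B36, 47B80, 37K10, 31A15}

\begin{document}

\begin{abstract}
Kotani theory recovers the absolutely continuous spectrum of an ergodic Jacobi matrix from its Lyapunov exponent, but it does not separate point spectrum from singular continuous spectrum. We consider ergodic families that are invariant under the Toda flow. They generalize the isospectral tori of inverse spectral theory and exist on every compact real set of positive capacity. We prove that for such a family the Lyapunov exponent determines all three spectral types, by an explicit integral test. If the exponent vanishes on the spectrum, the spectrum is pure point exactly where the relative capacities in Wiener's criterion are square integrable. For Julia sets of sequences of quadratic polynomials, this gives a sharp transition from singular continuous to pure point spectrum.
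\end{abstract}

\maketitle

\section{Introduction}

Of the three spectral types of a one-dimensional ergodic operator, only one is governed by a general theory: the a.c.\ spectrum is the essential closure of the zero set of the Lyapunov exponent \cite{Ko}. About the singular spectrum the exponent says much less. Its positivity leads to p.p.\ spectrum in the Anderson model \cite{SW}, yet it is compatible with purely s.c.\ spectrum, as for the Almost Mathieu operator with a Liouville frequency \cite{AS}. When the exponent vanishes on a spectrum of zero length, eigenvalues have been excluded one model at a time, for instance for the Fibonacci Hamiltonian \cite{DL} and the critical Almost Mathieu operator \cite{Ji}.

We work with Jacobi matrices
\[
(Ju)_n=a_nu_{n-1}+b_nu_n+a_{n+1}u_{n+1},\qquad a_n\ge0,\quad b_n\in\bbR,
\]
on $\ell^2(\bbZ)$, with standard basis $\{e_n\}$ and shift $Se_n=e_{n+1}$. Let $\cJ$ be the compact space of such matrices with $\|J\|\le K$, in the topology of entrywise convergence; the constant $K$ is arbitrary. Let $\mu_J$ be the spectral measure of $e_0$. A shift invariant probability measure on $\cJ$ with $\bbE\log a_0>-\infty$ has density of states and Lyapunov exponent
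\begin{equation}\label{eq:thouless}
N=\bbE\,\mu_J,\qquad \gamma(z)=\int\log|z-s|\,N(ds)-\bbE\log a_0 .
\end{equation}

Inverse spectral theory starts from a compact set $\sE\subset\bbR$. If $\sE$ has finitely many gaps or, more generally, is homogeneous, the reflectionless matrices with spectrum $\sE$ form a torus and have purely a.c.\ spectrum \cite{SY}. The Haar measure of this torus is invariant under the shift and also under the Toda flow \cite{Te,VY}
\begin{equation}\label{eq:toda}
\dot a_n=\tfrac12a_n(b_n-b_{n-1}),\qquad \dot b_n=a_{n+1}^2-a_n^2 .
\end{equation}
Far less is known for sets of zero length. Shift invariant measures with a prescribed Lyapunov exponent were constructed in \cite{CK,HR}, but the constructions do not identify the type of the singular spectrum. The best understood examples come from real Julia sets \cite{BBM,PVY,EKLY}. For the Julia set of $z^2-\lambda$, $\lambda>3$, Eichinger, Luki\'c and Yuditskii \cite{ELY} proved that no matrix in the hull generated by the equilibrium measure has an eigenvalue. Their proof relies on the exact renormalization of that model. It leaves open whether the absence of eigenvalues is a property of the set, and which property this would be.

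In this paper we determine the almost sure spectral type for an arbitrary set. Of the structure of the torus we keep only its two symmetries. Let $J(t)$ be the solution of \eqref{eq:toda} with $J(0)=J$. Then $J^{n,t}=S^{-n}J(t)S^n$ defines an action of $\bbZ\times\bbR$ on $\cJ$.

\begin{definition}
A \emph{Toda ensemble} is a probability measure $\bbP$ on $\cJ$ that is invariant and ergodic for this action and satisfies $\bbE\log a_0>-\infty$.
\end{definition}

Write $I(x,r)=[x-r,x+r]$ and
\begin{equation}\label{eq:W}
W(x)=\int\frac{N(ds)}{\gamma(x+i|s-x|)}\in(0,\infty],\qquad x\in\bbR .
\end{equation}
We split $\bbR$ into three Borel sets, which depend only on $\gamma$:
\begin{align*}
\Spp&=\{x\mid W(x)<\infty\},\\
\Sac&=\{x\mid W(x)=\infty,\ \textstyle\limsup_{r\to0}N(I(x,r))/r<\infty\},\\
\Ssc&=\{x\mid W(x)=\infty,\ \textstyle\limsup_{r\to0}N(I(x,r))/r=\infty\}.
\end{align*}

\begin{theorem}\label{mt}
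For every Toda ensemble, almost surely the spectral measures of $J$ are pure point on $\Spp$, purely absolutely continuous on $\Sac$, and purely singular continuous on $\Ssc$.
\end{theorem}

The assertion about $\Sac$ is in line with Kotani theory \cite{Ko,Ko2}; the new content is the division of the singular spectrum. Since $W(x)\le1/\gamma(x)$, the spectrum is pure point wherever $\gamma>0$. By the example in \cite{AS}, Toda invariance cannot be dropped.

For a prescribed spectrum the test becomes geometric. Let $\sE\subset\bbR$ be compact, with logarithmic capacity $\capa\sE>0$, equilibrium measure $\mu_\sE$ and Green function
\[
G_\sE(z)=\int\log|z-s|\,\mu_\sE(ds)-\log\capa\sE .
\]
An \emph{isospectral ensemble} of $\sE$ is a $\bbZ\times\bbR$ invariant probability measure, not necessarily ergodic, such that $\sigma(J)\subset\sE$ almost surely and $\bbE\log a_0\ge\log\capa\sE$. The Haar measure of an isospectral torus is an example. So is any weak limit of the Haar measures of finite gap sets decreasing to $\sE$. So is any weak limit of Toda time averages of an ergodic family whose Lyapunov exponent vanishes on its spectrum $\sE$, see Remark~\ref{r:examples}. Define the relative capacity
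\[
c_\sE(x,r)=\left(\log\frac{r}{\capa(\sE\cap I(x,r))}\right)^{-1}\in\Bigl[0,\frac1{\log2}\Bigr].
\]

\begin{theorem}\label{t:sets}
Every compact set $\sE\subset\bbR$ of positive capacity has an isospectral ensemble. For each of them, $N=\mu_\sE$, $\gamma=G_\sE$, and the conclusion of Theorem~\ref{mt} holds with
\begin{equation}\label{eq:wiener2}
\Spp=\Bigl\{x\Bigm|\int_0^1c_\sE(x,r)^2\,\frac{dr}r<\infty\Bigr\}.
\end{equation}
\end{theorem}

Without the square, \eqref{eq:wiener2} is Wiener's criterion for $x$ to be irregular for the Dirichlet problem. The irregular points of $\sE$ form a polar set, whereas the squared integral can converge on all of $\sE$. For a uniformly perfect set, $c_\sE$ is bounded below on $\sE\times(0,1)$ \cite{Po}. Thus the middle third Cantor set, and every real polynomial Julia set of zero length \cite{MR}, gives purely s.c.\ spectrum in each of its isospectral ensembles.

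Both singular types occur once the quadratic polynomial is allowed to vary from step to step, as in \cite{Go,AG}. Let
\begin{equation}\label{eq:julia}
T_n(z)=\lambda_n(z^2-1)+1,\qquad \sE=\bigcap_{n\ge1}(T_n\circ\dots\circ T_1)^{-1}([-1,1]),
\end{equation}
and put $\Lambda_n=\sum_{k\ge1}2^{-k}\log\lambda_{n+k}$. Constant sequences $\lambda_n>2$ give, up to scaling, the Julia sets of $z^2-\lambda$, $\lambda>2$.

\begin{theorem}\label{t:julia}
Let $\inf\lambda_n>2$ and $\Lambda_0<\infty$. The set \eqref{eq:julia} has zero length and positive capacity. In each of its isospectral ensembles, almost surely $J$ has pure point spectrum if $\sum_n1/\Lambda_n<\infty$, and purely singular continuous spectrum otherwise. In particular, for $\lambda_n=\exp(n^p)$ the spectrum is singular continuous if $0\le p\le1$ and pure point if $p>1$.
\end{theorem}

The proofs rest on an exact formula for the second moment of the spectral measure. There is a nondecreasing function $v$ such that
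\begin{equation}\label{eq:intro2}
\bbE\bigl[\mu_J(dx)\mu_J(ds)\bigr]=\frac{v(s)-v(x)}{s-x}\,N(dx)N(ds),\qquad s\ne x .
\end{equation}
The mass missing from the right side lies on the diagonal, so it comes from eigenvalues. We obtain \eqref{eq:intro2} from a stationary version of the div--curl lemma of Murat and Tartar \cite{Ta}. Up to normalization, $v$ is the effective velocity of the theory of soliton gases, and it solves the linear integral equation of that theory. This equation goes back to El \cite{El}; for the Toda lattice it was studied by Spohn \cite{Sp}, Aggarwal \cite{Ag} and Aggarwal--Nicoletti \cite{AN}. We need it for arbitrary, possibly singular, $N$, and derive it from subharmonicity of Lyapunov exponents, a tool going back to \cite{CS}. A local analysis of the equation then shows that mass is missing exactly where $W<\infty$.

Our statements hold almost surely, and the hull in \cite{ELY} is not itself Toda invariant, so Theorem~\ref{t:julia} does not contain the theorem proved there. We do not know whether, in Theorem~\ref{t:sets}, Toda invariance can be replaced by rational independence of the gap labels.

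\noindent\textbf{Structure of the paper:} Section 2 contains the second moment formula and the equation for $v$. Section 3 treats the points where $W$ diverges. Section 4 treats those where it converges and completes the proof of Theorem~\ref{mt}. Theorems~\ref{t:sets} and \ref{t:julia} are proved in Section 5.

\section{Toda ensembles and the effective velocity}

\subsection{Background: Toda flow and Lyapunov exponent}

Let $B=B(J)$ be the antisymmetric tridiagonal matrix with $B_{n-1,n}=a_n/2$. The system \eqref{eq:toda} is the Lax equation $\dot J=[B,J]$. For bounded data it has a unique global bounded solution, and
\begin{equation}\label{eq:lax}
J(t)=O(t)JO(t)^*,\qquad \dot O=B(J(t))O,\quad O(0)=I,
\end{equation}
with $O(t)$ real orthogonal \cite[Chapter 12]{Te}. The flow is continuous on $\cJ$, by Gronwall's inequality in the norm $\sup_n2^{-|n|}(|a_n|+|b_n|)$. For its action on ergodic families see \cite{Kn}.

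In Sections 2--4 we fix a Toda ensemble. By the Thouless formula \cite{CK,HR}, the function $\gamma$ in \eqref{eq:thouless} is the mean growth rate of the transfer matrices, so $\gamma\ge0$ on $\bbC$. Hence $\log|x-\cdot|\in L^1(N)$ for every $x$, and $N$ has no atoms. Note also that a fixed $N$-null set is almost surely $\mu_J$-null.

For a real harmonic function $f$ we write $\nabla f=f_x-if_y$. In the upper half-plane $\bbC_+$, $\gamma$ is positive and harmonic, so
\begin{equation}\label{eq:harnack}
|\nabla\gamma(z)|\le\frac{\gamma(z)}{\Im z},\qquad e^{-1}\le\frac{\gamma(s+ir)}{\gamma(x+ir)}\le e\quad\text{if }|s-x|\le r .
\end{equation}
Moreover, $y\,\partial_y\gamma(x+iy)=\int\frac{y^2}{(s-x)^2+y^2}N(ds)$. Together with \eqref{eq:harnack}, this shows that $\gamma(x+iy)$ is increasing in $y$, that $\gamma(x+iy)/y$ is nonincreasing, and that
\begin{equation}\label{eq:Ngamma}
N(I(x,2r))\le5\gamma(x+ir).
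\end{equation}

\subsection{Conservation laws and the second moment}

For a function $f$ on $\cJ$ we write $f_n(t)=f(J^{n,t})$.

\begin{definition}
A \emph{conservation law} is a pair $(\rho,j)$ of real Borel functions, with $\rho\in L^1(\bbP)$ and $j$ bounded, such that almost surely
\[
\rho_n(t)-\rho_n(0)=\int_0^t(j_{n+1}-j_n)\qquad\text{for all }n,t .
\]
Its \emph{height function} is $h_n(t)=\sum_{k=0}^{n-1}\rho_k(0)+\int_0^tj_n$, $n\ge0$.
\end{definition}

Thus $h_0(0)=0$, $h_{n+1}-h_n=\rho_n$ and $\dot h_n=j_n$.

\begin{lemma}\label{l:divcurl}
For every conservation law,
\begin{equation}\label{eq:lln}
\sup_{0\le n\le L,\ |t|\le L}\bbE\bigl|h_n(t)-n\,\bbE\rho-t\,\bbE j\bigr|=o(L),\qquad L\to\infty .
\end{equation}
If $(\rho,j)$ and $(\tilde\rho,\tilde j)$ are conservation laws with $\rho,\tilde\rho$ bounded, then
\begin{equation}\label{eq:divcurl}
\bbE\bigl[\rho_0(\tilde j_0+\tilde j_1)-\tilde\rho_0(j_0+j_1)\bigr]=2\bigl(\bbE\rho\,\bbE\tilde j-\bbE\tilde\rho\,\bbE j\bigr).
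\end{equation}
\end{lemma}

\begin{proof}
By the mean ergodic theorem, $\frac1n\sum_{k<n}\rho_k(0)$ converges in $L^1$ to a shift invariant function. Replacing $\rho_k(0)$ by $\rho_k(t)$ changes the average by $O(|t|/n)$, so the limit is also invariant under the flow. By ergodicity it equals $\bbE\rho$. Similarly, $\frac1t\int_0^tj_0$ converges in $L^1$, as $|t|\to\infty$, to a flow invariant function. Replacing $j_0$ by $j_1$ changes this average by $(\rho_0(t)-\rho_0(0))/t$, which tends to zero in $L^1$, so the limit equals $\bbE j$. Since $\int_0^tj_n$ has the same law as $\int_0^tj_0$, \eqref{eq:lln} follows.

The difference of the two sides of \eqref{eq:divcurl} is unchanged if we subtract from each of the four functions its mean. So we may assume that all means vanish. For almost every $t$,
\[
\rho_n(\tilde j_n+\tilde j_{n+1})-\tilde\rho_n(j_n+j_{n+1})
=2(h_{n+1}\tilde j_{n+1}-h_n\tilde j_n)-\frac d{dt}\bigl[(h_n+h_{n+1})\tilde\rho_n\bigr].
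\]
Sum over $0\le n<L$, integrate over $0\le t\le L$ and take expectations. On the left we get $L^2$ times the left side of \eqref{eq:divcurl}. On the right only boundary terms remain, and they are $o(L^2)$ by \eqref{eq:lln}.
\end{proof}

For a bounded real Borel function $f$, the Cauchy--Schwarz inequality and shift invariance give $|\bbE\,a_0f(J)_{-1,0}|\le K\int|f|\,dN$. Hence there is a function $v$, with $|v|\le2K$, such that
\begin{equation}\label{eq:v}
2\,\bbE\bigl[a_0f(J)_{-1,0}\bigr]=\int fv\,dN .
\end{equation}
Taking $f=1$ gives $\int v\,dN=0$.

\begin{lemma}\label{l:moment}
The function $v$ can be chosen nondecreasing on $\bbR$. With this choice, put
\[
\kappa(x,s)=\frac{v(s)-v(x)}{s-x}\ge0,\qquad \alpha(x)=1-\int\kappa(x,s)\,N(ds),
\]
\[
\sigma_x(ds)=\alpha(x)\delta_x(ds)+\kappa(x,s)N(ds).
\]
Then $\alpha\ge0$ $N$-a.e., and
\begin{equation}\label{eq:moment}
\bbE\bigl[\mu_J(dx)\mu_J(ds)\bigr]=N(dx)\,\sigma_x(ds).
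\end{equation}
Almost surely, $\mu_J$ is pure point on $\{\alpha>0\}$ and continuous on $\{\alpha=0\}$.
\end{lemma}

\begin{proof}
Let $\varphi_J(x)$ be a bounded real Borel function of $(J,x)$ that does not change when $J$ is replaced by $J^{n,t}$. Put $F=\varphi_J(J)$, $\rho=F_{00}$ and $j=a_0F_{-1,0}$. By \eqref{eq:lax}, $\dot F=[B,F]$, so
\[
\dot F_{nn}=a_{n+1}F_{n,n+1}-a_nF_{n-1,n}.
\]
Thus $(\rho,j)$ is a conservation law, and
\begin{equation}\label{eq:flux}
\rho_0=\int\varphi_J\,d\mu_J,\qquad j_0+j_1=(JF)_{00}-b_0F_{00}=\int(x-b_0)\varphi_J(x)\,\mu_J(dx).
\end{equation}

We use two choices of a function $\chi_J(x)$: the constant $1$, and the indicator that $x$ is not an eigenvalue of $J$. The latter is invariant by \eqref{eq:lax}, and it is Borel because $\mu_{J^{n,0}}(\{x\})$ is upper semicontinuous in $(J,x)$. Let $\mu_J^\chi=\chi_J\mu_J$ and $N^\chi=\bbE\mu^\chi_J\le N$. Define $v^\chi\in L^\infty(N^\chi)$ as in \eqref{eq:v}, by
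\[
2\,\bbE\bigl[a_0(\chi_Jf)(J)_{-1,0}\bigr]=\int fv^\chi\,dN^\chi,\qquad |v^\chi|\le2K .
\]
Apply \eqref{eq:divcurl} to the laws generated by $\chi_Jf$ and by $g$, for arbitrary bounded $f,g$. The terms with $b_0$ in \eqref{eq:flux} cancel, and we obtain the identity of measures
\begin{equation}\label{eq:chi}
(s-x)\,\bbE\bigl[\mu^\chi_J(dx)\mu_J(ds)\bigr]=\bigl(v(s)-v^\chi(x)\bigr)N^\chi(dx)N(ds).
\end{equation}

Let $v_-(x)$ be the $N$-essential supremum of $v$ on $(-\infty,x)$, and $v_+(x)$ the $N$-essential infimum on $(x,\infty)$; on null half-lines we use the values $-2K$ and $2K$, respectively. The left side of \eqref{eq:chi} has the sign of $s-x$, so
\[
v_-\le v^\chi\le v_+\qquad N^\chi\text{-a.e.}
\]
The function $v_-$ is nondecreasing. At all but countably many $x\in\supp N$ it is continuous and $N((x,x+\e))>0$ for all $\e>0$. At such points $v_+(x)\le v_-(x+\e)\to v_-(x)$. Since $N$ has no atoms, $v^\chi=v_-$ $N^\chi$-a.e., \emph{for both choices of} $\chi$. We take $v=v_-$ from now on. Then \eqref{eq:chi} reads
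\begin{equation}\label{eq:chi2}
\bbE\bigl[\mu^\chi_J(dx)\mu_J(ds)\bigr]=\kappa(x,s)N^\chi(dx)N(ds),\qquad s\ne x .
\end{equation}

The first marginal of $\bbE[\mu^\chi_J\otimes\mu_J]$ is $N^\chi$. By \eqref{eq:chi2}, its part on the diagonal therefore projects to $\alpha N^\chi$. For $\chi=1$ this gives $\alpha\ge0$ $N$-a.e., formula \eqref{eq:moment}, and
\[
\bbE\sum_{x:\,\alpha(x)=0}\mu_J(\{x\})^2=0 .
\]
For the second choice, $\mu_J^\chi$ is the continuous part of $\mu_J$, so there is no mass on the diagonal. Hence $\alpha N^\chi=0$, that is, $\mu^\chi_J(\{\alpha>0\})=0$ almost surely.
\end{proof}

\subsection{Lyapunov exponent in a moving frame}

Define
\[
U(z)=\Re z-\bbE b_0+\int\log|z-s|\,v(s)N(ds),\qquad z\in\bbC .
\]
We will see that $U/2$ is the Lyapunov exponent in the time direction, taken with a sign.

\begin{lemma}\label{l:subh}
For every real $c\ne0$, $\Delta|U-c\gamma|\ge0$ in $\bbC$ in the sense of distributions.
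\end{lemma}

\begin{proof}
Almost surely all $a_n$ are positive. For $z\in\bbC_+$ let $\psi^\pm$ be the solutions of $J\psi=z\psi$ that are square summable at $\pm\infty$, and put
\[
p=a_0\frac{\psi^+_{-1}}{\psi^+_0}=z-b_0+a_1^2m_+,\qquad q=a_0\frac{\psi^-_{-1}}{\psi^-_0}=-a_0^2m_- .
\]
Here $m_\pm$ are the Weyl functions of the restrictions of $J$ to $\pm n\ge1$. For fixed $z$, the functions $p$, $q$ and $p'=\partial_zp$ are bounded in $J$, while $\Im p\ge\Im z$ and $\Im q<0$. Both $p$ and $q$ solve the equations
\begin{equation}\label{eq:riccati}
p_0+\frac{a_1^2}{p_1}=z-b_0,\qquad \dot p=a_0^2-(z-b_0)p+p^2 .
\end{equation}
The first is the eigenvalue equation. For the second, note that the resolvent $R=(J-z)^{-1}$ satisfies
\[
R_{00}=\frac1{q-p},\qquad a_0R_{-1,0}=qR_{00},\qquad a_0^2R_{-1,-1}=pqR_{00},
\]
and substitute this into the following consequences of $\dot R=[B,R]$:
\[
\dot R_{00}=1+(z-b_0)R_{00}-2a_0R_{-1,0},\qquad \frac d{dt}(a_0R_{-1,0})=a_0^2(R_{00}-R_{-1,-1}).
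\]

By \eqref{eq:riccati}, the pair
\[
\rho=\log|a_1/p_1|,\qquad j=\Re\bigl(\tfrac12(z-b_0)-p\bigr)
\]
is a conservation law. To find its means, consider the bounded function $H=p'/(p-q)$. Differentiating \eqref{eq:riccati} in $z$, we get
\[
H_1-H_0=\frac{p_1'}{p_1}+R_{00},\qquad \dot H=p'-1+a_0R_{-1,0}.
\]
Both left sides have mean zero, so
\[
\bbE\,\frac{p'}p=\int\frac{N(ds)}{z-s},\qquad \bbE\,p'=1+\frac12\int\frac{v(s)N(ds)}{z-s}.
\]
We integrate from $z=i\infty$, where $p=z-b_0+O(1/z)$, and use $\int v\,dN=0$. The result is
\begin{equation}\label{eq:means}
\bbE\rho=-\gamma(z),\qquad \bbE j=-\tfrac12U(z).
\end{equation}

Now let $\tau=-2/c$. For $z\in\bbC$ define $M_z(J)=A_z(J(\tau))Z_z(\tau)$, where
\[
A_z(J)=\frac1{a_1}\begin{pmatrix}z-b_0&-1\\a_1^2&0\end{pmatrix},\quad
\dot Z_z=\begin{pmatrix}\frac{z-b_0(t)}2&-1\\a_0(t)^2&-\frac{z-b_0(t)}2\end{pmatrix}Z_z,\quad Z_z(0)=I .
\]
This matrix is entire in $z$ and has determinant one. Locally uniformly in $z$, $\log\|M_z\|$ has an integrable majorant. Let $M_z^{(k)}$ be its $k$-fold cocycle product over the measure preserving map $J\mapsto J^{1,\tau}$. The functions $k^{-1}\bbE\log\|M^{(k)}_z\|$ are nonnegative and subharmonic in $\bbC$. Along $k=2^m$ they decrease, so their limit $L(z)$ is subharmonic.

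For $z\in\bbC_+$, \eqref{eq:riccati} shows that the cocycle preserves the directions $\binom1p$ and $\binom1q$, and that $M^{(k)}_z$ acts on the first with a factor of modulus $\exp h_k(k\tau)$, where $h$ is the height function of $(\rho,j)$. The matrix formed by these two columns is bounded and has bounded inverse. Therefore $\log\|M_z^{(k)}\|=|h_k(k\tau)|+O(1)$. By \eqref{eq:lln} and \eqref{eq:means}, $L=|\gamma-U/c|$ in $\bbC_+$. By symmetry this holds in $\bbC\setminus\bbR$, hence almost everywhere in $\bbC$.
\end{proof}

\begin{lemma}\label{l:velocity}
For $N$-a.e.\ $x$, $U(x)=v(x)\gamma(x)$.
\end{lemma}

\begin{proof}
We use the locality of the Riesz measure \cite[Section 4]{BT}: if $f_1,f_2$ are locally bounded subharmonic functions, then the measures $\Delta\max(f_1,f_2)$ and $\Delta f_1$ coincide on the Borel set $\{f_1>f_2\}$.

Fix $c\ne0$ and $C>2K+|c|$, and let $f_1=U+C\gamma$, $f_2=(C+c)\gamma$. These are subharmonic, as is $C\gamma-U$. They are locally bounded, since $\gamma\ge0$ and $f_1=2C\gamma-(C\gamma-U)$. We have
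\[
|U-c\gamma|=2\max(f_1,f_2)-f_1-f_2 .
\]
So on $\{U>c\gamma\}$ the Laplacian of $|U-c\gamma|$ equals $\Delta(f_1-f_2)=2\pi(v-c)N$. By Lemma~\ref{l:subh}, $v\ge c$ $N$-a.e.\ on this set. In the same way, $v\le c$ $N$-a.e.\ on $\{U<c\gamma\}$. Outside an $N$-null set both implications hold for all rational $c\neq0$. If $\gamma(x)>0$, they give $v(x)=U(x)/\gamma(x)$. If $\gamma(x)=0$, they give $U(x)=0$, because $v$ is bounded.
\end{proof}

\section{Main theorem: divergent case}

Let $X$ be the set of $x\in\bbR$ with $\alpha(x)\ge0$ and $U(x)=v(x)\gamma(x)$. Then $N(X)=1$, and $\sigma_x$ is a probability measure for $x\in X$. For such $x$ put
\[
\Phi_x=U-v(x)\gamma .
\]
This function is harmonic in $\bbC_+$, and $\Phi_x(x+iy)\to0$ as $y\to0$ by dominated convergence. Its gradient is
\begin{equation}\label{eq:grad}
\nabla\Phi_x(z)=1+\int\frac{v(u)-v(x)}{z-u}\,N(du)=\int\frac{z-x}{z-u}\,\sigma_x(du).
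\end{equation}
For a Herglotz function $m$, the Schwarz lemma gives $|m'(z)|\le|m(z)|/\Im z$, so $y|m(x+iy)|$ is nondecreasing in $y$. Hence $|\nabla\Phi_x(x+iy)|$ is nondecreasing, and
\begin{equation}\label{eq:vertical}
|\Phi_x(x+iy)|\le y\,|\nabla\Phi_x(x+ir)|,\qquad 0<y\le r .
\end{equation}

For fixed $x\in X$ we introduce
\begin{align*}
Q(r)&=\int\min\Bigl(1,\frac r{|u-x|}\Bigr)\sigma_x(du),\\
D(r)&=\int\min\Bigl(\frac{|u-x|}r,\frac r{|u-x|}\Bigr)\sigma_x(du).
\end{align*}
These are smoothed versions of the mass of $\sigma_x$ within distance $r$ of $x$, and at distance about $r$. Clearly $D\le Q$ and $\sigma_x(I(x,r))\le Q(r)$. The function $Q$ is positive, concave and nondecreasing, $Q(r)/r$ is nonincreasing, $Q(0+)=\alpha(x)$ and $Q(\infty)=1$. We also put
\[
w(ds)=\frac{N(ds)}{\gamma(x+i|s-x|)},\qquad W(x,r)=w(\bbR\setminus I(x,r)).
\]
The next lemma is used in both cases. It says that $\sigma_x(ds)$ is roughly $Q(|s-x|)\,w(ds)$.

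\begin{lemma}\label{l:key}
Let $x,s\in X$, $r=|s-x|>0$, $\kappa=\kappa(x,s)$ and $0<\e\le1$. Then
\begin{equation}\label{eq:key}
\bigl|\kappa\,\gamma(s+i\e r)-Q(r)\bigr|\le6\e\,Q(r)+\frac4\e D(r)+\e\kappa\,r|\nabla\gamma(s+ir)| .
\end{equation}
\end{lemma}

\begin{proof}
We place the origin at $x$. Let $z=\xi+i\e r$ with $|\xi|\le r$. For real $u$,
\begin{equation}\label{eq:kernel}
|z-u|\ge\tfrac\e2\max(r,|u|).
\end{equation}
Consequently,
\[
\Bigl|\frac z{z-u}-1\Bigr|\le\frac2\e\,\frac{|u|}r\quad(|u|\le r),\qquad
\Bigl|\frac z{z-u}-\frac r{|u|}\Bigr|\le\frac4\e\,\frac r{|u|}\quad(|u|>r),
\]
and \eqref{eq:grad} gives
\begin{equation}\label{eq:horizontal}
|\nabla\Phi_0(z)-Q(r)|\le\frac4\e D(r).
\end{equation}
In particular, the case $\e=1$ gives $|\nabla\Phi_0(s+ir)|\le5Q(r)$. Directly from \eqref{eq:grad}, $|\nabla\Phi_0(ir)|\le Q(r)$.

We estimate $\Phi_0(i\e r)$ by \eqref{eq:vertical} and integrate \eqref{eq:horizontal} from $i\e r$ to $s+i\e r$. This yields
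\[
|\Phi_0(s+i\e r)-sQ(r)|\le\e rQ(r)+\frac{4r}\e D(r).
\]
Next, $\Phi_0-\Phi_s=\kappa s\gamma$. Applying \eqref{eq:vertical} at the point $s$, we get
\[
|\Phi_s(s+i\e r)|\le\e r|\nabla\Phi_s(s+ir)|\le\e r\bigl(5Q(r)+\kappa r|\nabla\gamma(s+ir)|\bigr).
\]
Adding the last two estimates and dividing by $r=|s|$ proves \eqref{eq:key}.
\end{proof}

\begin{lemma}\label{l:decay}
There is an absolute constant $c_0>0$ such that for all $x\in X$ and $r>0$,
\[
\sigma_x(I(x,r))\le Q(r)\le e^{1-c_0W(x,2r)} .
\]
In particular, $W(x)=\infty$ implies $\alpha(x)=0$.
\end{lemma}

\begin{proof}
Take $\e=1/12$ in \eqref{eq:key}. By \eqref{eq:harnack} and the monotonicity of $\gamma$,
\[
\gamma(s+i\e r)+\e r|\nabla\gamma(s+ir)|\le\tfrac{13}{12}\gamma(s+ir)\le3\gamma(x+ir).
\]
Thus for $s\in X\setminus\{x\}$,
\[
Q(|s-x|)\le6\kappa(x,s)\,\gamma(x+i|s-x|)+96D(|s-x|).
\]
Integrate this against $w$ over $V_y=\{s\mid y<|s-x|\le2y\}$. On $V_y$ we have $Q(|s-x|)\ge Q(y)$ and $D(|s-x|)\le2D(y)$. Also $\sigma_x(V_y)\le2D(y)$, and $w(V_y)\le5$ by \eqref{eq:Ngamma}. Therefore
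\begin{equation}\label{eq:annulus}
Q(y)\,w(V_y)\le12D(y)+960D(y)\le1000D(y).
\end{equation}

Since $Q'(y)=\int_{|u-x|>y}|u-x|^{-1}\sigma_x(du)$ almost everywhere, Fubini's theorem gives $D(y)=\frac2y\int_0^y\eta\,Q'(\eta)\,d\eta$. Let $\theta(\eta)=\eta Q'(\eta)/Q(\eta)\in[0,1]$. Then $D(y)/Q(y)\le\frac2y\int_0^y\theta$, and \eqref{eq:annulus} implies
\begin{align*}
(\log2)\,W(x,2r)&\le\int_r^\infty w(V_y)\frac{dy}y\le2000\int_r^\infty\frac1{y^2}\int_0^y\theta(\eta)\,d\eta\,dy\\
&\le2000\Bigl(1+\int_r^\infty\theta(\eta)\frac{d\eta}\eta\Bigr)=2000\Bigl(1+\log\frac1{Q(r)}\Bigr).\qedhere
\end{align*}
\end{proof}

\begin{theorem}\label{t:div}
Almost surely, $\mu_J$ is absolutely continuous on $\Sac$ and singular continuous on $\Ssc$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{l:moment} and \ref{l:decay}, almost surely $\mu_J$ is continuous on $\Sac\cup\Ssc$. The set $\Ssc$ has zero Lebesgue measure, which proves the second claim.

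The restriction of $N$ to $\Sac$ is absolutely continuous. So the bounded monotone function $v$ is differentiable at $N$-a.e.\ $x\in\Sac$, and then $\kappa(x,\cdot)$ is bounded. Since also $\alpha(x)=0$, the sets
\[
X_M=\{x\in X\cap\Sac\mid\sigma_x(I(x,r))\le Mr\text{ for all }r>0\},\qquad M=1,2,\dots,
\]
cover $\Sac$ up to an $N$-null set. By \eqref{eq:moment} and Fatou's lemma,
\[
\bbE\int_{X_M}\liminf_{r\to0}\frac{\mu_J(I(x,r))}r\,\mu_J(dx)\le M .
\]
The integrand is infinite almost everywhere with respect to the singular part of $\mu_J$. Hence this part almost surely vanishes on every $X_M$.
\end{proof}

\begin{remark}\label{r:modulus}
Lemma~\ref{l:decay} also gives a modulus of continuity. If $W(x)=\infty$, let $r_k(x)$ be the largest solution of $W(x,2r)=k$, $k\ge1$. By \eqref{eq:moment},
\[
\bbE\int_{\{W=\infty\}}\sum_ke^{c_0k/2}\mu_J\bigl(I(x,r_k(x))\bigr)\,\mu_J(dx)<\infty .
\]
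So almost surely, for $\mu_J$-a.e.\ such $x$, $\mu_J(I(x,r))=O(e^{-c_0W(x,2r)/2})$ as $r\to0$.
\end{remark}

\section{Main theorem: convergent case}

\subsection{Mass on the diagonal}

We first discard a null set of points at which $N$ or $\sigma_x$ is too thin. In the next lemma, $1/0=\infty$.

\begin{lemma}\label{l:energy}
For $N$-a.e.\ $x\in X$,
\begin{equation}\label{eq:energy}
\int\frac{N(ds)}{|s-x|}=\infty\qquad\text{and}\qquad\int\frac{\sigma_x(ds)}{|s-x|}=\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu$ be any finite measure on $\bbR$. If $\int|s-x|^{-1}\nu(ds)<\infty$, then $\nu(I(x,r))/r\to0$, and by the differentiation theorem such points form a $\nu$-null set. For $\nu=N$ this is the first claim. Let $Y$ be the set where the second integral is at most $M$. By \eqref{eq:moment},
\[
\bbE\int_Y\int\frac{\mu_J(ds)}{|s-x|}\,\mu_J(dx)\le M .
\]
Taking $\nu=\mu_J$, we conclude that $\mu_J(Y)=0$ almost surely, so $N(Y)=0$.
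\end{proof}

\begin{lemma}\label{l:atom}
If $x\in X$ satisfies \eqref{eq:energy} and $W(x)<\infty$, then $\alpha(x)>0$.
\end{lemma}

\begin{proof}
We again place the origin at $x$. The measure $w$ is now finite and has no atoms. The function $r/\gamma(ir)$ is nondecreasing, and it tends to zero as $r\to0$: otherwise the first part of \eqref{eq:energy} would give $W(x)=\infty$.

Let $|s|=r$. The monotonicity of $\gamma(iy)$ and of $\gamma(iy)/y$ gives
\[
\min(1,r/|u|)\,\gamma(i|u|)\le\gamma(ir).
\]
Using \eqref{eq:kernel} with $\e=1$, we get for any $r_0>0$
\[
r|\nabla\gamma(s+ir)|\le2\int\min\Bigl(1,\frac r{|u|}\Bigr)N(du)\le2\gamma(ir)\,w(I(0,r_0))+\frac{2r}{r_0}.
\]
As $r_0$ is arbitrary, the left side is $o(\gamma(ir))$ as $r\to0$. By \eqref{eq:harnack}, it is at most $\frac12\gamma(s+ir)$ for small $r$. Then \eqref{eq:key} with $\e=1$ gives $\kappa(0,s)\gamma(s+ir)\le22Q(r)$ for $s\in X$. Using \eqref{eq:harnack} once more, we find $r_1>0$ such that
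\begin{equation}\label{eq:upper}
\sigma_0(ds)\le60\,Q(|s|)\,w(ds)\qquad\text{on }0<|s|\le r_1 .
\end{equation}
Decrease $r_1$ so that $60\,w(I(0,r_1))\le\frac12$.

The monotonicity of $Q(y)$ and of $Q(y)/y$ gives $\min(1,r/|s|)\,Q(|s|)\le Q(r)$ for all $s\neq0$ and $r>0$. We split the integral defining $Q(r)$ into the parts $s=0$, $0<|s|\le r_1$ and $|s|>r_1$. By \eqref{eq:upper},
\[
Q(r)\le\alpha(0)+\tfrac12Q(r)+\frac r{r_1}.
\]
If $\alpha(0)=0$, it follows by monotone convergence that
\[
\int\frac{\sigma_0(ds)}{|s|}=\lim_{r\to0}\frac{Q(r)}r\le\frac2{r_1},
\]
which contradicts \eqref{eq:energy}.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{theorem}\label{t:conv}
Almost surely, $\mu_J$ is pure point on $\Spp$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{l:energy} and \ref{l:atom}, $\alpha>0$ $N$-a.e.\ on $\Spp$. Now apply Lemma~\ref{l:moment}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt}]
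Theorems~\ref{t:div} and \ref{t:conv} prove the assertion for the spectral measure of $e_0$. By shift invariance, it holds almost surely for all $e_n$ at once, and hence for every vector in $\ell^2(\bbZ)$.
\end{proof}

\section{Prescribed spectrum}

\subsection{Isospectral ensembles}

Let $\sE\subset[-K,K]$ be compact with $\capa\sE>0$. The set $\cJ_\sE=\{J\in\cJ\mid\sigma(J)\subset\sE\}$ is invariant. It is closed, since convergence in $\cJ$ implies strong convergence. The functional $\bbE\log a_0$ is upper semicontinuous under weak convergence of measures. On shift invariant measures it is preserved by the Toda flow, by the first equation in \eqref{eq:toda}. We use standard facts of potential theory from \cite{Ra}.

\begin{lemma}\label{l:exist}
The set $\sE$ has an isospectral ensemble. Almost every ergodic component of any isospectral ensemble of $\sE$ is a Toda ensemble with $N=\mu_\sE$ and $\gamma=G_\sE$.
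\end{lemma}

\begin{proof}
Let $J_+$ be the half-line Jacobi matrix of $\mu_\sE$, and $P_n$ the monic orthogonal polynomials. By Jensen's inequality and $G_\sE\ge0$,
\[
a_1\cdots a_n=\|P_n\|_{L^2(\mu_\sE)}\ge\exp\int\log|P_n|\,d\mu_\sE\ge(\capa\sE)^n .
\]
Take $x_0\in\sE$ and $J=x_0I\oplus J_+\in\cJ_\sE$. Any weak limit point of $\frac1L\sum_{n=1}^L\delta_{J^{n,0}}$ is shift invariant and satisfies $\bbE\log a_0\ge\log\capa\sE$. Average it over the Toda flow on $[0,L]$ and take a limit point again. The result is an isospectral ensemble.

Consider now any isospectral ensemble. Almost every ergodic component has $\bbE\log a_0>-\infty$, so it is a Toda ensemble, with $\supp N\subset\sE$. Integrating $\gamma\ge0$ against $N$, we get for this component
\[
\bbE\log a_0\le\iint\log|x-s|\,N(dx)N(ds)\le\log\capa\sE .
\]
The average of the left side over the components is at least $\log\capa\sE$. So both inequalities are equalities for almost every component. By uniqueness of the equilibrium measure, $N=\mu_\sE$, and then $\gamma=G_\sE$.
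\end{proof}

\begin{remark}\label{r:examples}
Semicontinuity also justifies the examples in the introduction. If finite gap sets $\sE^{(k)}$ decrease to $\sE$, their Haar measures satisfy $\bbE\log a_0=\log\capa\sE^{(k)}\ge\log\capa\sE$, and every limit point is carried by $\bigcap_k\cJ_{\sE^{(k)}}=\cJ_\sE$. If an ergodic family has $\gamma=0$ on its spectrum $\sE$, integrating \eqref{eq:thouless} against $\mu_\sE$ gives $\bbE\log a_0\ge\log\capa\sE$, and this passes to limits of time averages.
\end{remark}

\subsection{The test in terms of capacity}

We write $\asymp$ for two-sided bounds with positive constants. The following comparison of mass and capacity is of the kind familiar from proofs of Wiener's criterion.

\begin{lemma}\label{l:cap}
Let $N=\mu_\sE$ and $\gamma=G_\sE$. For every $x\in\bbR$, $W(x)<\infty$ if and only if $\int_0^1c_\sE(x,r)^2\,dr/r<\infty$.
\end{lemma}

\begin{proof}
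Take $x=0$ and write $\sE_r=\sE\cap I(0,r)$, $c(r)=c_\sE(0,r)$, $n(r)=\mu_\sE(\sE_r)$. The mean of $G_\sE$ on the circle $|z|=r$ is
\[
g(r)=\int\log\max(r,|s|)\,\mu_\sE(ds)-\log\capa\sE,\qquad rg'(r)=n(r).
\]
Clearly $g(r)\le G_\sE(ir)$, and Harnack's inequality with $G_\sE\ge0$ gives the reverse bound up to a constant. So $g(2r)\asymp g(r)\asymp G_\sE(ir)$, and $k(r)=n(r)/g(r)$ is bounded by \eqref{eq:Ngamma}. Integration by parts gives
\begin{equation}\label{eq:parts}
W(0,r)\asymp\int_r^\infty\frac{dn(y)}{g(y)}=\int_r^\infty k(y)^2\,\frac{dy}y-k(r).
\end{equation}
It remains to prove that, with an absolute constant $C$,
\begin{equation}\label{eq:kc}
k(r)\le Cc(r),\qquad c(r)\le9k(2r).
\end{equation}

If $\capa\sE_r=0$, then $k(r)=c(r)=0$. Otherwise we use the Poisson--Jensen formula in the disk $|z|<2r$,
\begin{equation}\label{eq:PJ}
G_\sE(z)+\int_{\sE_{2r}}\log\frac{|4r^2-zs|}{2r|z-s|}\,\mu_\sE(ds)=P(z),
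\end{equation}
where $P$ is the Poisson integral of $G_\sE$. For $z\in[-r,r]$ we have $g(2r)/3\le P(z)\le3g(2r)$. The kernel is nonnegative and lies between $\log(r/|z-s|)$ and $\log(3r/|z-s|)$.

First drop $G_\sE(z)\ge0$, restrict the integral in \eqref{eq:PJ} to $\sE_r$, and integrate in $z$ against $\mu_\sE$ on $\sE_r$. By the definition of capacity,
\[
n(r)^2\log\frac r{\capa\sE_r}\le3g(2r)\,n(r),
\]
which gives the first part of \eqref{eq:kc}. Next integrate \eqref{eq:PJ} against the equilibrium measure of $\sE_r$. Since $G_\sE=0$ quasi-everywhere on $\sE$, Frostman's theorem gives
\[
\frac{g(2r)}3\le n(2r)\log\frac{3r}{\capa\sE_r}\le\frac{3n(2r)}{c(r)},
\]
where we used $\capa\sE_r\le r/2$. This is the second part.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sets}]
By Lemma~\ref{l:exist}, Theorem~\ref{mt} applies to almost every ergodic component, with the same three sets. Lemma~\ref{l:cap} identifies $\Spp$.
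\end{proof}

\begin{remark}
If $\sE$ is uniformly perfect, \eqref{eq:parts} and \eqref{eq:kc} give $W(x,r)\ge\delta\log(1/r)-C$ on $\sE$, with $\delta>0$. By Remark~\ref{r:modulus}, the spectral measures then almost surely vanish on all sets of Hausdorff dimension less than $c_0\delta/2$.
\end{remark}

\subsection{Sequences of quadratic polynomials}

\begin{proof}[Proof of Theorem~\ref{t:julia}]
All implied constants depend only on $\lambda_*=\inf\lambda_n$. Let $F_n=T_n\circ\dots\circ T_1$, $F_0(z)=z$. The set $T_n^{-1}([-1,1])$ consists of two subintervals of $[-1,1]$, at distance at least $2\sqrt{1-2/\lambda_*}$. So the sets $F_n^{-1}([-1,1])$ decrease, and each consists of $2^n$ disjoint intervals.

Let $\sE^n$ be the set \eqref{eq:julia} for the sequence $\lambda_{n+1},\lambda_{n+2},\dots$, so that $\sE=F_n^{-1}(\sE^n)$. The leading coefficient of $F_n$ is $\prod_{k\le n}\lambda_k^{2^{n-k}}$. The formulas for polynomial preimages and for decreasing limits \cite[Chapter 5]{Ra} give
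\[
\capa\sE^n=e^{-\Lambda_n}>0,\qquad G_\sE=2^{-n}G_{\sE^n}\circ F_n .
\]
In particular, each of the $2^n$ intervals has $\mu_\sE$-measure $2^{-n}$. Since $\sE^n\subset[-1,1]$ and $\Lambda_n>\log2$, we also have $G_{\sE^n}(i)\asymp\Lambda_n$.

The critical value of $T_k$ is $1-\lambda_k$, and $T_k(u)\ge|u|$ for real $|u|\ge1$. So $F_n$ has no critical values in the disk $|z|<\lambda_*-1$, whose radius exceeds $1$. Fix $x\in\sE$, and let $\phi$ be the branch of $F_n^{-1}$ in this disk with $x\in I_n=\phi([-1,1])$. It is real on the real line. By the Koebe distortion theorem,
\begin{equation}\label{eq:koebe}
|\phi(z)-\phi(\zeta)|\asymp|I_n|\,|z-\zeta|,\qquad|z|,|\zeta|\le1 .
\end{equation}
Thus at each step at least a fixed proportion of every interval is removed. Hence $\sE$ has zero length and $\bigcap_nI_n=\{x\}$.

If $s\in\sE\cap(I_n\setminus I_{n+1})$, then $F_n(x)$ and $F_n(s)$ lie in different components of $T_{n+1}^{-1}([-1,1])$, so $|s-x|\asymp|I_n|$. Also by \eqref{eq:koebe}, $|\phi(i)-x|\asymp|I_n|$ and $2|\Im\phi(i)|=|\phi(i)-\phi(-i)|\asymp|I_n|$. By symmetry of $G_\sE$ and Harnack's inequality,
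\[
G_\sE(x+i|s-x|)\asymp G_\sE(\phi(i))=2^{-n}G_{\sE^n}(i)\asymp2^{-n}\Lambda_n .
\]
Since $\mu_\sE(I_n\setminus I_{n+1})=2^{-n-1}$, we obtain
\[
W(x)\asymp\sum_{n\ge0}\frac1{\Lambda_n},\qquad x\in\sE .
\]
If the series converges, then $\sE\subset\Spp$, and the spectrum is pure point by Theorem~\ref{t:sets}. If it diverges, the spectral measures are continuous, and they are singular because $\sE$ has zero length. Finally, for $\lambda_n=\exp(n^p)$, $p\ge0$, the ratio $\Lambda_n/(n+1)^p$ is bounded above and below.
\end{proof}

\end{document}
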